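\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert_v}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\P}{\mathbb{P}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sparse Thue--Mahler equations}
\author{Claude}
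\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of solutions of a Thue--Mahler equation, over $\Q$ or over any totally real field, is bounded in terms of the set of places and the number of nonzero coefficients of the form, independently of its degree. For forms of large degree over $\Q$ the bound is quadratic in the number of coefficients and linear in the sum of the primes, and it also applies to the exceptional set in Mahler's theorem on the prime-to-$S$ part of the values.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial with few terms has few real zeros and few $p$-adic zeros, whatever its degree. The first statement is Descartes' rule and the second is a theorem of Lenstra \cite{Lenstra}. Siegel \cite{Siegel} asked whether the number of terms also controls the number of integer solutions of a Diophantine equation. For Thue equations over $\Z$ this question has been studied in detail \cite{Mueller, MS87, MS88, AB, Bengoechea}. In this paper we answer it for Thue--Mahler equations. We first recall what is known in the classical case.

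\subsection{Sparse Thue equations}\label{sec:classical}

Consider a binary form of degree $r$ with $s+1\geq 2$ nonzero coefficients:
\be\label{eq:form}
F(X,Y)=\sum_{i=0}^s a_iX^{r_i}Y^{r-r_i},\qquad 0=r_0<r_1<\cdots<r_s=r .
\ee
Suppose for the moment that $F\in\Z[X,Y]$ is irreducible and $r\geq 3$. Bombieri and Schmidt \cite{BS} proved that the equation $\abs{F(x,y)}=1$ has $O(r)$ integer solutions. After the cases of binomials \cite{Mueller} and trinomials \cite{MS87}, Mueller and Schmidt \cite{MS88} removed the dependence on the degree. They showed that the number of integer solutions of $\abs{F(x,y)}\leq m$ is
\be\label{eq:MS}
O\big(s^2m^{2/r}(1+\log m^{1/r})\big).
\ee
Under additional hypotheses, the dependence on $s$ was improved by Akhtari and Bengoechea \cite{AB} and by Bengoechea \cite{Bengoechea}.

\begin{example}[How many solutions can a sparse equation have?]\label{ex:lower}
For every $r\geq s$ the form
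\[
F(X,Y)=X^r+Y^{r-s+1}\prod_{j=1}^{s-1}(Y-jX)
\]
has $s+1$ nonzero coefficients, and it takes the value $1$ at $(0,1)$ and at $(1,0),\ldots,(1,s-1)$. Thus a bound which is independent of the degree must grow at least linearly with $s$.
\end{example}

The Thue--Mahler equation attached to $F$ and to distinct primes $p_1,\ldots,p_t$ is
\be\label{eq:TM}
\abs{F(x,y)}=p_1^{z_1}\cdots p_t^{z_t},\qquad \gcd(x,y)=1,
\ee
where the exponents $z_j\geq 0$ are also unknown. Mahler \cite{Mahler} proved that it has finitely many solutions; see \cite{EGS} for the later history. Improving on Bombieri \cite{Bombieri}, Evertse \cite{Evertse} showed that there are at most $(5\cdot 10^6r)^{t+1}$ solutions up to sign. Absolute bounds for some special equations of this type are given by Mosunov \cite{Mosunov}.

The estimate \eqref{eq:MS} says nothing about \eqref{eq:TM}, whose right hand side is unbounded. Moreover, the usual way of removing a prime from the right hand side is a linear change of variables, which destroys sparsity. To our knowledge, no bound for \eqref{eq:TM} that is independent of the degree has been obtained for $s\geq 2$ and $t\geq 1$.

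\subsection{Sparse Thue--Mahler equations}

Let $K$ be a totally real number field of degree $D$. For a place $v$ of $K$, let $\abs{\cdot}_v$ be the absolute value which extends the usual real or $p$-adic absolute value of $\Q$, and put
\[
\norm{x}=\abs{x}_v^{\,n_v},\qquad n_v=\frac{[K_v:\Q_v]}{D}.
\]
Let $S$ be a set of $\sigma$ places which contains the infinite ones, and let $\OO_S$ be the ring of $S$-integers. For $z\in\OO_S$ we write
\[
\mathrm{N}_S(z)=\prod_{v\in S}\norm{z}.
\]
This equals $1$ when $z$ is an $S$-unit. For $K=\Q$ and a nonzero integer $z$, it is the largest positive divisor of $z$ which is coprime to the primes in $S$.

For a finite place $v$ above $p$, with valuation ring $\OO_v\subset K_v$, let $u_v$ be the order of the group $(\OO_v/p^*\OO_v)^\times$. Here $p^*=p$ if $p$ is odd and $p^*=4$ if $p=2$. When $K=\Q$ we have $u_p\leq p$. We set
\be\label{eq:Nv}
N_v=\begin{cases}4s&\text{if $v$ is real,}\\ 2s^2u_v&\text{if $v$ is finite.}\end{cases}
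\ee
Our main result is the following; it is proved in Section~\ref{sec:howmany}.

\begin{theorem}[Sparse Thue--Mahler bound]\label{thm:main}
Let $F\in\OO_S[X,Y]$ be as in \eqref{eq:form}, with
\[
r\geq 4\cdot 10^5\,D\,s^2\sigma^2 .
\]
Then the number of points of $\P^1(K)$ which have a representative $(x,y)\in\OO_S^2$ with $\mathrm{N}_S(F(x,y))\leq e^{r/20}$ is at most
\[
4+10\sum_{v\in S}N_v .
\]
In particular, this bounds the number of solutions of $F(x,y)\in\OO_S^\times$ in $\OO_S^2$, up to multiplication by $S$-units.
\end{theorem}

We make some comments on the statement and on its proof.

First, there is no hypothesis on the size of the coefficients or on the discriminant. The form may be reducible, and it may have multiple factors.

Second, the bound is a sum over the places of $S$, whereas the bounds in \cite{Bombieri, Evertse} are exponential in $\sigma$. Some lower bound on the degree is necessary for this. Indeed, for fixed degree, Erd\H{o}s, Stewart and Tijdeman \cite{EST} constructed equations \eqref{eq:TM} involving the first $t$ primes whose number of solutions exceeds every fixed power of $t$.

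Third, the proof treats one place at a time. We measure a solution by the height of the vector of the $s+1$ terms of $F(x,y)$. At some place $v\in S$, the cancellation among these terms is a definite proportion of that height. The points of $K_v^\times$ where such a cancellation occurs can be covered by $N_v$ very small sets (Proposition~\ref{prop:cover}), and each of these sets accounts for boundedly many solutions (Theorem~\ref{thm:local}). The division into small, medium and large solutions goes back to \cite{MS88}. The $p$-adic covering is a quantitative form of the zero count in \cite{Lenstra}, and the large solutions are handled by the method of Thue and Siegel.

Fourth, the degrees excluded in Theorem~\ref{thm:main} are bounded in terms of $s$ and $S$. This gives the answer to Siegel's question in all degrees.

\begin{corollary}\label{cor:alldegrees}
Let $F\in\OO_S[X,Y]$ be irreducible over $K$, of degree at least $3$, with $s+1$ nonzero coefficients. Up to multiplication by $S$-units, the number of $(x,y)\in\OO_S^2$ with $F(x,y)\in\OO_S^\times$ is at most
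\[
\max\Big\{\big(2\cdot 10^{12}Ds^2\sigma^2\big)^{\sigma},\ 4+10\sum_{v\in S}N_v\Big\}.
\]
\end{corollary}

\begin{proof}
Since $F$ is irreducible, it has the shape \eqref{eq:form}. If $r\geq4\cdot10^5Ds^2\sigma^2$ we apply Theorem~\ref{thm:main}. Otherwise we apply the theorem of Evertse \cite{Evertse}, according to which an irreducible form of degree $r\geq3$ has at most $(5\cdot10^6r)^\sigma$ such classes of solutions.
\end{proof}

\begin{remark}
The method has two limitations. It does not cover fields with a complex place, and the bound depends on the primes in $S$ and not only on their number. Both have the same cause: we count solutions by the zeros of $F(X,1)$ in $K_v$ which they approximate. The polynomial $X^r-1$ has $r$ complex zeros, and it has $p-1$ zeros in $\Q_p$ when $p-1$ divides $r$. We also do not know whether the factor $s^2$ in Theorem~\ref{thm:main} can be replaced by $s$.
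\end{remark}

\subsection{Applications}

When $S$ consists of the infinite places, Theorem~\ref{thm:main} concerns Thue equations over the ring of integers of $K$. It gives at most $4+40Ds$ classes of solutions as soon as $r\geq4\cdot10^5D^3s^2$. By Example~\ref{ex:lower}, this is the correct order in $s$.

For $K=\Q$ we obtain the following. The second part concerns Mahler's theorem that the prime-to-$S$ part of $F(x,y)$ is large with finitely many exceptions: it bounds the number of exceptions independently of the degree and of the coefficients.

\begin{theorem}\label{thm:Q}
Let $F\in\Z[X,Y]$ be as in \eqref{eq:form}, let $S=\{\infty,p_1,\ldots,p_t\}$, and put
\[
N=40s+20s^2(p_1+\cdots+p_t).
\]
\begin{enumerate}
\item If $r\geq4\cdot10^5s^2(t+1)^2$, then \eqref{eq:TM} has at most $N+4$ solutions $(x,y)$ up to sign.
\item Let $0<\varepsilon\leq1$ and $r\geq10^5s^2(t+1)^2\varepsilon^{-2}$. With at most $N$ exceptions up to sign, every pair of coprime nonzero integers $x,y$ satisfies
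\[
\mathrm{N}_S(F(x,y))>\left(\frac{\max(\abs{x},\abs{y})^r}{\max_i\abs{a_i}}\right)^{1-\varepsilon}.
\]
\end{enumerate}
\end{theorem}

\section{Preliminaries}

\subsection{Notation}\ \\

\begin{tabular}{rcl}
$K$, $D$ &--& A totally real number field and its degree\\
$\abs{\cdot}_v$, $\norm{\cdot}$ &--& The two normalizations at $v$, extended to an algebraic closure $\overline{K}_v$\\
$h$ &--& The absolute logarithmic height of a number or of a projective point\\
$f$ &--& The polynomial $F(X,1)=\sum_{i=0}^s a_iX^{r_i}$, with all $a_i\in K^\times$\\
$N_v$ &--& The number defined in \eqref{eq:Nv}\\
$L(R)$ &--& The sum of the absolute values of the coefficients of $R\in\Z[X,Y]$\\
$\partial_j$ &--& The divided derivative $\frac{1}{j!}\frac{\partial^j}{\partial X^j}$
\end{tabular}

\medskip

Since $n_v\leq1$, the function $\norm{\cdot}$ satisfies the triangle inequality.

\subsection{Heights}

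For $x_0,\ldots,x_m\in K$, not all zero, we have
\[
h(x_0:\cdots:x_m)=\sum_v\log\max_i\norm{x_i},
\]
and $h(\gamma)=h(1:\gamma)$. We use Northcott's theorem and the following standard facts; see \cite[Chapter 1]{BG}.
\begin{itemize}
\item[(H1)] (Liouville's inequality.) If $\gamma\in\overline K_v^\times$ is algebraic and $[K(\gamma):K]\leq m$, then $\log\norm{\gamma}\geq-m\,h(\gamma)$.
\item[(H2)] For nonzero $R\in\Z[X,Y]$ we have
\[
h(R(\gamma,\gamma'))\leq\log L(R)+h(\gamma)\deg_XR+h(\gamma')\deg_YR .
\]
In particular $h(\gamma-\gamma')\leq h(\gamma)+h(\gamma')+\log2$.
\item[(H3)] If $\alpha\in\overline K_v$ is a zero of a nonzero polynomial over $K$ whose vector of coefficients has projective height at most $B$, then $h(\alpha)\leq B+\log2$ and $\norm{\alpha}\leq2e^B$.
\item[(H4)] If a nonzero $W\in\Z[X]$ vanishes to order at least $m$ at $\gamma$, then $m\,h(\gamma)\leq\log L(W)$.
\end{itemize}
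We also need the following result of Schinzel \cite{Schinzel}.

\begin{theorem}[Schinzel]\label{thm:schinzel}
A totally real algebraic number $\gamma\neq0,\pm1$ satisfies $h(\gamma)\geq\frac12\log\frac{1+\sqrt5}{2}>0.24$.
\end{theorem}

\subsection{The height of the vector of terms}

\begin{definition}
For $\xi\in K^\times$ we put
\[
h_f(\xi)=h(a_0:a_1\xi^{r_1}:\cdots:a_s\xi^{r_s}).
\]
For $\xi\in K_v^\times$ we define the \emph{cancellation at $v$} by
\[
\lambda_v(\xi)=\log\frac{\max_i\norm{a_i\xi^{r_i}}}{\norm{f(\xi)}},
\]
with $\lambda_v(\xi)=+\infty$ if $f(\xi)=0$.
\end{definition}

Neither function changes if $f$ is multiplied by a constant. If $f(X)$ is replaced by $f(\xi_0X)$ with $\xi_0\in K^\times$, then both are composed with $\xi\mapsto\xi_0\xi$. This substitution preserves the exponents $r_i$, and we will use it to move one solution to the point $1$.

\begin{lemma}\label{lem:heights}
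For all $\xi,\eta\in K^\times$ we have
\[
\big|\,h_f(\xi)-r\,h(\xi/\eta)\,\big|\leq h_f(\eta).
\]
In particular, there are at most two $\xi\in K^\times$ with $h_f(\xi)<r/10$.
\end{lemma}

\begin{proof}
The ratio of two coordinates of a projective point has height at most that of the point. Since $(\xi/\eta)^r$ is the quotient of $a_s\xi^r/a_0$ by $a_s\eta^r/a_0$, we get
\be\label{eq:ratio}
r\,h(\xi/\eta)\leq h_f(\xi)+h_f(\eta).
\ee
At every place, $\max_i\norm{a_i\xi^{r_i}}\leq\max_i\norm{a_i\eta^{r_i}}\cdot\max(1,\norm{\xi/\eta})^r$. Hence $h_f(\xi)\leq h_f(\eta)+r\,h(\xi/\eta)$, and the first claim follows. If $h_f(\xi)$ and $h_f(\eta)$ are both less than $r/10$, then $h(\xi/\eta)<1/5$ by \eqref{eq:ratio}, so that $\xi=\pm\eta$ by Theorem~\ref{thm:schinzel}.
\end{proof}

\begin{lemma}\label{lem:mult}
Every zero of $f$ has multiplicity at most $s$.
\end{lemma}

\begin{proof}
At a zero $\alpha$ of multiplicity greater than $s$, applying $(X\frac{d}{dX})^j$ gives $\sum_i r_i^ja_i\alpha^{r_i}=0$ for $j=0,\ldots,s$. The Vandermonde matrix $(r_i^j)$ is invertible, so all the terms $a_i\alpha^{r_i}$ vanish. This is impossible, as $a_0\neq0$.
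\end{proof}

\subsection{Siegel's lemma}

We use the following version, for which we refer to \cite[Proposition D.4.2]{HS}.

\begin{lemma}[Siegel's lemma]\label{lem:siegel}
Consider $k$ homogeneous linear equations in $T$ unknowns, with coefficients in a number field of degree at most $n$, where $T\geq2nk$. Suppose that the coefficients are not all zero, and that the projective point formed by all of them has height at most $A$. Then there is a nonzero solution in $\Z^T$ whose entries are at most $Te^A$ in absolute value.
\end{lemma}

\section{Sublevel sets}

In this section we study the sets
\[
E_v(\Lambda)=\{\xi\in K_v^\times:\lambda_v(\xi)\geq\Lambda\}.
\]
In the next statement neither the number of pieces nor the exponent depends on $r$.

\begin{proposition}\label{prop:cover}
Let $r\geq48s$ and $\Lambda\geq4s\log r$. Then $E_v(\Lambda)$ is a union of at most $N_v$ sets $\Omega$ such that
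\[
\norm{\xi/\eta-1}\leq e^{-\Lambda/(4s)}\qquad\text{for all }\xi,\eta\in\Omega .
\]
\end{proposition}

Put $\delta=e^{-\Lambda/n_v}$, so that $\delta\leq r^{-4s}$ and
\[
E_v(\Lambda)=\big\{\xi\in K_v^\times:\abs{f(\xi)}_v\leq\delta\max_i\abs{a_i\xi^{r_i}}_v\big\}.
\]
It suffices to find pieces on which
\be\label{eq:diam}
\abs{\xi/\eta-1}_v\leq r\,\delta^{1/(2s)}.
\ee
Indeed, raising \eqref{eq:diam} to the power $n_v$ gives $\norm{\xi/\eta-1}\leq re^{-\Lambda/(2s)}\leq e^{-\Lambda/(4s)}$. We treat the two kinds of places separately, and we drop the index $v$ from $\abs{\cdot}_v$.

\subsection{Real places}

\begin{proof}[Proof of Proposition~\ref{prop:cover} for $v$ real]
Replacing $f(X)$ by $f(-X)$ exchanges the two signs. It is therefore enough to cover the positive part of $E_v(\Lambda)$ by $2s$ pieces. This part is contained in
\[
E=\{\xi>0:\abs{f(\xi)}\leq\delta g(\xi)\},\qquad g(X)=\sum_i\abs{a_i}X^{r_i}.
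\]
As $\abs{f}/g$ tends to $1$ at $0$ and at $\infty$, the set $E$ is compact. The left endpoint of each of its components is a zero of $f-\delta g$ or of $f+\delta g$. These two polynomials have $s+1$ nonzero terms, so by Descartes' rule each has at most $s$ positive zeros. Hence $E$ has at most $2s$ components.

We bound the length of a component by a finite difference argument of Tur\'an type. Suppose that $E$ contains $[\xi,\xi u^s]$, where $u=e^\theta$ and $0<\theta\leq1/(rs)$. Choose $i$ for which $\abs{a_i}\xi^{r_i}$ is largest, and write $\prod_{j\neq i}(Z-u^{r_j})=\sum_{k=0}^sc_kZ^k$. Then
\be\label{eq:difference}
\sum_{k=0}^sc_kf(\xi u^k)=a_i\xi^{r_i}\prod_{j\neq i}(u^{r_i}-u^{r_j}).
\ee
We have $\abs{u^{r_i}-u^{r_j}}\geq u-1\geq\theta$ for $j\neq i$, and $\sum_k\abs{c_k}\leq(1+e)^s\leq4^s$. Moreover, for $0\leq k\leq s$,
\[
\abs{f(\xi u^k)}\leq\delta g(\xi u^k)\leq\delta u^{rs}g(\xi)\leq\delta\,e\,(s+1)\abs{a_i}\xi^{r_i}.
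\]
Thus \eqref{eq:difference} gives $\theta^s\leq4^se(s+1)\delta$, and so $\theta\leq24\,\delta^{1/s}$.

Since $24\,\delta^{1/s}\leq24r^{-4}<1/(rs)$, it follows that every component has length at most $24s\,\delta^{1/s}\leq1$ in the coordinate $\log\xi$. Two points of one component therefore satisfy $\abs{\xi/\eta-1}\leq48s\,\delta^{1/s}$, which implies \eqref{eq:diam}.
\end{proof}

\subsection{Finite places}

\begin{proof}[Proof of Proposition~\ref{prop:cover} for $v$ finite]
If $\xi\in E_v(\Lambda)$, then the maximum of the $\abs{a_i\xi^{r_i}}$ is attained at least twice. Hence $\log\abs{\xi}$ is a breakpoint of the convex function $x\mapsto\max_i(\log\abs{a_i}+r_ix)$, which has at most $s$ breakpoints. It follows that $E_v(\Lambda)$ meets at most $su_v$ cosets $\xi_0(1+p^*\OO_v)$. We cover its intersection with one such coset by $2s$ pieces.

Put $\rho=\abs{p^*}$. The map $w\mapsto\xi_0\exp(p^*w)$ is a bijection from $\OO_v$ onto the coset. If $w,w'$ correspond to $\xi,\eta$, then $\abs{\xi/\eta-1}=\rho\abs{w-w'}$. After dividing $f$ by a constant of $K_v$, we may assume that the numbers $C_i=a_i\xi_0^{r_i}$ satisfy $\max_i\abs{C_i}=1$. The set to be covered is then $\{w\in\OO_v:\abs{\varphi(w)}\leq\delta\}$, where
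\[
\varphi(w)=\sum_{i=0}^sC_i\exp(r_ip^*w)=\sum_{j\geq0}m_j\frac{(p^*)^j}{j!}w^j,\qquad m_j=\sum_{i=0}^sC_ir_i^j .
\]

Let $\mu=\max_{0\leq j\leq s}\abs{m_j}$. The sequence $(m_j)$ satisfies the linear recurrence whose characteristic polynomial is the monic polynomial $\prod_i(Z-r_i)\in\Z[Z]$. Therefore $\abs{m_j}\leq\mu$ for all $j$. Next, choose $i$ with $\abs{C_i}=1$. The number $C_i\prod_{j\neq i}(r_i-r_j)$ is an integral linear combination of $m_0,\ldots,m_s$, and $\abs{r_i-r_j}\geq1/r$. Therefore $\mu\geq r^{-s}$.

Let $G$ be the largest absolute value of a coefficient of $\varphi$, and let $d$ be the largest index at which it is attained. We have $G\geq\mu\rho^s$. On the other hand $1/\abs{j!}\leq p^{j/(p-1)}\leq\rho^{-j/2}$, so the $j$-th coefficient has absolute value at most $\mu\rho^{j/2}$. Hence $d\leq2s$. By the Weierstrass preparation theorem there are $w_1,\ldots,w_d$ in the closed unit disc of $\overline K_v$ such that
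\[
\abs{\varphi(w)}=G\prod_{k=1}^d\abs{w-w_k}\qquad\text{for all }w\in\OO_v .
\]

Put $\Theta=\delta r^s\rho^{-s}$, so that $\delta/G\leq\Theta$. If $\Theta\geq1$, we take all of $\OO_v$ as a single piece. If $\Theta<1$ and $\abs{\varphi(w)}\leq\delta$, then $d\geq1$ and $\abs{w-w_k}\leq\Theta^{1/d}\leq\Theta^{1/(2s)}$ for some $k$, which gives at most $2s$ pieces. In both cases each piece has diameter at most $\Theta^{1/(2s)}$ in the coordinate $w$. On such a piece,
\[
\abs{\xi/\eta-1}\leq\rho\,\Theta^{1/(2s)}=(\rho r)^{1/2}\delta^{1/(2s)},
\]
which implies \eqref{eq:diam}.
\end{proof}

\section{Counting points of large cancellation}

The following lemma is a form of the Thue--Siegel principle; compare \cite{BombieriTS, BM}. We include the classical argument in order to have simple explicit constants.

\begin{lemma}[Thue--Siegel principle]\label{lem:TS}
Let $\alpha\in\overline K_v$ be algebraic of degree at most $n$ over $\Q$. Let $b\geq1$ be such that $h(\alpha)\leq b$ and $\norm{\alpha}\leq e^b$. Then there is at most one $\xi\in K$ with
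\[
h(\xi)\geq100\,nb\qquad\text{and}\qquad\log\norm{\xi-\alpha}\leq-30\sqrt n\,h(\xi).
\]
\end{lemma}

\begin{proof}
Suppose that $\xi_1\neq\xi_2$ are two such numbers, with heights $h_1\leq h_2$. By (H1) and (H2),
\[
-h_1-h_2-\log2\leq\log\norm{\xi_1-\xi_2}\leq\log2-30\sqrt n\,h_1 ,
\]
so $h_2\geq8\sqrt n\,h_1$. Put
\[
\ell=\lceil\sqrt n\,\rceil,\qquad k=\lceil h_2/h_1\rceil,\qquad M=\lceil2nk/\ell\rceil .
\]
We have $k\leq2h_2/h_1$ and $\sqrt n\,k\leq M\leq3\sqrt n\,k$. Consequently
\be\label{eq:params}
\ell\leq2\sqrt n\leq k/4,\qquad\ell\leq M,\qquad2nk\leq M\ell\leq3nk,\qquad Mh_1\leq6\sqrt n\,h_2 .
\ee

We first construct an auxiliary polynomial. We look for a nonzero $P\in\Z[X,Y]$ with $\deg_XP<M$, $\deg_YP<\ell$ and
\be\label{eq:vanish}
\partial_jP(\alpha,\alpha)=0\qquad(0\leq j<k).
\ee
These are $k$ linear equations in $M\ell\geq2nk$ unknowns. Each coefficient is a binomial coefficient of size at most $2^M$ times a power of $\alpha$ with exponent between $0$ and $2M$. By Lemma~\ref{lem:siegel} there is a solution $P$ whose coefficients are at most $M\ell\,2^Me^{2Mb}\leq e^{4Mb}$ in absolute value. It follows that
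\be\label{eq:length}
L(\partial_jP)\leq M\ell\,2^Me^{4Mb}\leq e^{6Mb}\qquad\text{for all }j\geq 0 .
\ee

Next we show that $Q(X)=P(X,\xi_2)$ has a low order of vanishing at $\xi_1$. If $Q$ were zero, then $\xi_2$ would be a zero of a nonzero integer polynomial with coefficients at most $e^{4Mb}$. By (H3) and \eqref{eq:params}, this would give $h_2\leq5Mb\leq Mh_1/(20n)<h_2$. So $Q\neq0$; let $i$ be its order of vanishing at $\xi_1$.

Write $P=\sum_{c<\ell}P_c(X)Y^c$, and let $P_{c_1},\ldots,P_{c_m}$ be a maximal linearly independent subfamily of the $P_c$. The Wronskian
\[
W=\det\big(\partial_{j-1}P_{c_\nu}\big)_{1\leq j,\nu\leq m}\in\Z[X]
\]
is nonzero. Expanding the determinant and using \eqref{eq:length}, we get $L(W)\leq e^{6\ell Mb}$. Since $Q$ is a nonzero linear combination of the $P_{c_\nu}$, we may replace one of them by $Q$, and this multiplies $W$ by a nonzero constant. Hence $W$ vanishes at $\xi_1$ to order at least $i-\ell$. By (H4) and \eqref{eq:params},
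\[
(i-\ell)h_1\leq6\ell Mb\leq18nkb\leq\tfrac{18}{100}kh_1 .
\]
As $\ell\leq k/4$, we conclude that $i\leq k/2$.

Finally, let $R=\partial_iP$ and $\gamma=R(\xi_1,\xi_2)\in K^\times$. Expand $R(\alpha+U,\alpha+V)$ as a polynomial in $U$ and $V$. By \eqref{eq:vanish}, every monomial which occurs is divisible by $V$ or by $U^{k-i}$. We substitute $U=\xi_1-\alpha$ and $V=\xi_2-\alpha$, both of absolute value at most $1$, and obtain
\[
\abs{\gamma}_v\leq L(R)\,\big(2\max(1,\abs{\alpha}_v)\big)^{2M}\max\big(\abs{\xi_1-\alpha}_v^{k-i},\abs{\xi_2-\alpha}_v\big).
\]
We raise this to the power $n_v\leq1$ and use $(k-i)h_1\geq h_2/2$. This gives
\[
\log\norm{\gamma}\leq10Mb-15\sqrt n\,h_2 .
\]
On the other hand, (H1), (H2) and \eqref{eq:length} give $\log\norm{\gamma}\geq-6Mb-Mh_1-\ell h_2$. Comparing the two estimates and using \eqref{eq:params}, we find
\[
15\sqrt n\,h_2\leq16Mb+Mh_1+\ell h_2\leq2Mh_1+\ell h_2\leq14\sqrt n\,h_2 ,
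\]
which is a contradiction.
\end{proof}

We can now count the points at which the cancellation at one place is a fixed proportion of $h_f$.

\begin{theorem}[Local counting theorem]\label{thm:local}
Let $v$ be a place of $K$, let $0<\kappa\leq1$, and suppose that $r\geq10^5D(s/\kappa)^2$. Then there are at most $10N_v$ elements $\xi\in K^\times$ with
\be\label{eq:solution}
\lambda_v(\xi)\geq\kappa\,h_f(\xi).
\ee
\end{theorem}

\begin{proof}
In this proof a \emph{solution} is an element of $K^\times$ which satisfies \eqref{eq:solution}. The hypothesis gives
\be\label{eq:hyp}
r\geq10^5,\qquad r\geq 48s,\qquad D\leq r,\qquad\frac{\kappa\sqrt r}{s}\geq300\sqrt D .
\ee
Put $A_0=8(s/\kappa)\log r$.

\medskip
\noindent\emph{Small solutions.} By \eqref{eq:hyp} we have $A_0\leq\frac{8}{300}\sqrt r\log r<r/10$. By Lemma~\ref{lem:heights}, at most two solutions have $h_f(\xi)<A_0$.

We may assume that there are other solutions. By Lemma~\ref{lem:heights} and Northcott's theorem, $h_f$ attains a minimum on them, say $B=h_f(\xi_0)$. Note that $B\geq A_0>90$.

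\medskip
\noindent\emph{Medium solutions.} We claim that for every $A\geq A_0$ at most $N_v$ solutions satisfy
\be\label{eq:window}
A\leq h_f(\xi)<\sqrt r\,A .
\ee
These solutions lie in $E_v(\kappa A)$, and $\kappa A\geq8s\log r$, so Proposition~\ref{prop:cover} applies. Suppose that two distinct ones, $\xi$ and $\eta$, lie in the same piece. By (H1), (H2) and \eqref{eq:ratio},
\[
\frac{\kappa A}{4s}\leq-\log\norm{\xi/\eta-1}\leq h(\xi/\eta)+\log2\leq\frac{2A}{\sqrt r}+\frac{\kappa A}{8s}.
\]
This gives $\kappa\sqrt r/s\leq16$, contrary to \eqref{eq:hyp}, and the claim follows. The interval $[B,r^4B)$ is the union of eight intervals of the form \eqref{eq:window}. Hence at most $8N_v$ solutions satisfy $B\leq h_f(\xi)<r^4B$.

\medskip
\noindent\emph{Large solutions.} It remains to count the solutions with $h_f(\xi)\geq r^4B$, which we call large. We replace $f(X)$ by $f(\xi_0X)/a_0$, and so assume that $\xi_0=1$ and $a_0=1$. The vector of coefficients of $f$ now has height $h_f(1)=B$. In particular $e^{-B}\leq\norm{a_i}\leq e^B$ for all $i$.

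By (H3), every zero $\alpha\in\overline K_v$ of $f$ satisfies
\be\label{eq:roots}
h(\alpha)\leq B+\log2\leq2B,\qquad\norm{\alpha}\leq e^{2B}.
\ee
The difference of two distinct zeros has height at most $3B$, and degree at most $r^2$ over $K$. By (H1),
\be\label{eq:separation}
\norm{\alpha-\alpha'}\geq e^{-3r^2B}\qquad(\alpha\neq\alpha').
\ee

Let $\xi$ be a large solution. Lemma~\ref{lem:heights} with $\eta=1$ gives $\abs{h_f(\xi)-r\,h(\xi)}\leq B$. Together with \eqref{eq:hyp}, this shows that
\be\label{eq:large}
h(\xi)\geq\tfrac12r^3B,\qquad h_f(\xi)\geq\tfrac12r\,h(\xi),\qquad\lambda_v(\xi)\geq\Lambda_1:=\kappa r^4B\geq300\,s\,r^3B .
\ee
In particular $f(\xi)\neq0$, by \eqref{eq:roots}.

We show that $\xi$ is very close to a zero of $f$. If $\norm{\xi}\geq2e^{2B}$, then $\norm{\xi-\alpha}\geq\norm{\xi}/2$ for every zero $\alpha$. This would give $\norm{f(\xi)}\geq e^{-B}2^{-r}\norm{\xi}^r$ and so $\lambda_v(\xi)\leq2B+r$, contrary to \eqref{eq:large}. Hence
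\be\label{eq:xibound}
\norm{\xi}\leq e^{3B},\qquad\max_i\norm{a_i\xi^{r_i}}\leq e^{4rB}.
\ee
Let $\alpha(\xi)$ be a zero of $f$ nearest to $\xi$, and let $m$ be its multiplicity. By \eqref{eq:separation}, every other zero $\alpha'$ satisfies $\norm{\xi-\alpha'}\geq\frac12\norm{\alpha(\xi)-\alpha'}\geq e^{-4r^2B}$. Factoring $f$, we obtain
\[
m\log\norm{\xi-\alpha(\xi)}\leq\log\norm{f(\xi)}+B+4r^3B\leq-\lambda_v(\xi)+5r^3B\leq-\tfrac12\lambda_v(\xi).
\]
Since $m\leq s$ by Lemma~\ref{lem:mult}, we conclude that
\be\label{eq:close}
\log\norm{\xi-\alpha(\xi)}\leq-\frac{\lambda_v(\xi)}{2s}.
\ee

Next we show that at most $N_v$ zeros occur as $\alpha(\xi)$. All large solutions lie in $E_v(\Lambda_1)$, to which we apply Proposition~\ref{prop:cover}. If two large solutions $\xi,\eta$ lie in the same piece, then by \eqref{eq:large}, \eqref{eq:xibound} and \eqref{eq:close},
\[
\norm{\alpha(\xi)-\alpha(\eta)}\leq2e^{-\Lambda_1/(2s)}+e^{3B}e^{-\Lambda_1/(4s)}\leq e^{4B-75r^3B}<e^{-3r^2B}.
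\]
By \eqref{eq:separation} we have $\alpha(\xi)=\alpha(\eta)$, as required.

Finally, each zero occurs for at most one large solution. To see this we apply Lemma~\ref{lem:TS} with $n=Dr$ and $b=2B$, which is allowed by \eqref{eq:roots}. By \eqref{eq:hyp} and \eqref{eq:large}, a large solution has $h(\xi)\geq\frac12r^3B\geq100\,nb$. Moreover, \eqref{eq:close} gives
\[
-\log\norm{\xi-\alpha(\xi)}\geq\frac{\kappa\,h_f(\xi)}{2s}\geq\frac{\kappa r}{4s}\,h(\xi)\geq75\sqrt{n}\,h(\xi).
\]
So both conditions of the lemma hold, and there are at most $N_v$ large solutions.

Altogether there are at most $2+8N_v+N_v\leq10N_v$ solutions.
\end{proof}

\section{How many solutions does a sparse Thue--Mahler equation have?}\label{sec:howmany}

We now sum Theorem~\ref{thm:local} over the places of $S$.

\begin{proposition}\label{prop:global}
Let $F\in\OO_S[X,Y]$ be as in \eqref{eq:form}, let $0<\varepsilon\leq1$, and suppose that $r\geq10^5D(s\sigma/\varepsilon)^2$. Then there are at most $10\sum_{v\in S}N_v$ elements $\xi\in K^\times$ which can be written as $\xi=x/y$ with $x,y\in\OO_S$ and
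\be\label{eq:global}
\mathrm{N}_S(F(x,y))\leq e^{(1-\varepsilon)h_f(\xi)}.
\ee
\end{proposition}

\begin{proof}
The terms $T_i=a_ix^{r_i}y^{r-r_i}=y^ra_i\xi^{r_i}$ are $S$-integers, and their sum is $F(x,y)$. Therefore
\[
h_f(\xi)=\sum_v\log\max_i\norm{T_i}\leq\sum_{v\in S}\log\max_i\norm{T_i},
\]
while $\lambda_v(\xi)=\log\max_i\norm{T_i}-\log\norm{F(x,y)}$ for every $v$. By \eqref{eq:global},
\[
\sum_{v\in S}\lambda_v(\xi)\geq h_f(\xi)-\log\mathrm{N}_S(F(x,y))\geq\varepsilon\,h_f(\xi).
\]
This also holds when $F(x,y)=0$, in which case the left hand side is $+\infty$. Hence $\lambda_v(\xi)\geq(\varepsilon/\sigma)h_f(\xi)$ for some $v\in S$. We apply Theorem~\ref{thm:local} with $\kappa=\varepsilon/\sigma$ to each $v\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two points of $\P^1(K)$ have $xy=0$. For the others put $\xi=x/y$. By Lemma~\ref{lem:heights}, at most two of them have $h_f(\xi)<r/10$. The remaining points counted in the theorem satisfy
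\[
\mathrm{N}_S(F(x,y))\leq e^{r/20}\leq e^{h_f(\xi)/2},
\]
and Proposition~\ref{prop:global} with $\varepsilon=1/2$ bounds their number by $10\sum_{v\in S}N_v$.

For the last assertion, suppose that $(x,y)$ and $(cx,cy)$ both give $S$-unit values of $F$, with $c\in K^\times$. Then $c^r$ is an $S$-unit, and so is $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Here $D=1$ and $\sigma=t+1$. Since $u_p\leq p$, we have $10\sum_{v\in S}N_v\leq N$. A point of $\P^1(\Q)$ determines a coprime pair $(x,y)$ up to sign, so part (1) follows from Theorem~\ref{thm:main}.

For part (2), Lemma~\ref{lem:heights} with $\eta=1$ gives
\[
h_f(x/y)\geq r\,h(x/y)-h_f(1)\geq\log\frac{\max(\abs{x},\abs{y})^r}{\max_i\abs{a_i}} .
\]
Hence every exceptional pair satisfies \eqref{eq:global}, and the result follows from Proposition~\ref{prop:global}.
\end{proof}

\end{document}
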